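# Nonconvex Hamilton–Jacobi equations in ergodic media: star-shaped Hamiltonians in the plane, and the sharp radial class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Armstrong, Tran and Yu proved that $(|p|^2-1)^2-V(x)$ homogenizes for every stationary ergodic potential. We extend this in the plane to "Mexican hats" with nonconvex walls. The main step is that every coercive planar Hamiltonian with star-shaped sublevel sets homogenizes, with no mixing assumption. In every dimension $d\ge2$, we also determine which piecewise strictly monotone radial profiles homogenize for all stationary ergodic potentials. This disproves a conjecture of Qian, Tran and Yu.

## 1. Results

Let $\Omega$ be a compact metric space with a continuous $\mathbb R^d$-action $\tau$ and an ergodic invariant probability $\mathbb P$ of full support. Let $H\in C(\mathbb R^d\times\Omega)$ be coercive in $p$, uniformly in $\omega$. We write $H(p,x)=H(p,\tau_x\omega)$.

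This setting includes $h(p)-V(x)$ for every bounded, uniformly continuous, stationary ergodic $V$, as in [ATY]. Indeed, the bound and the modulus of continuity of $V$ are almost surely constant, so its law has compact support in $C_{\rm loc}(\mathbb R^d)$. We call such a $V$ a *potential*.

We say that $H$ *homogenizes* if there is a continuous coercive $\overline H$ with the following property. Almost surely, for every $g\in BUC(\mathbb R^d)$, the viscosity solutions of
$$u^\varepsilon_t+H(Du^\varepsilon,x/\varepsilon)=0,\qquad u^\varepsilon(\cdot,0)=g$$
converge locally uniformly to the solution of $u_t+\overline H(Du)=0$ with the same data.

### Previous results

Homogenization holds for convex [S, RT] and level-set convex [AS, G3] Hamiltonians, and for all coercive Hamiltonians when $d=1$ [ATY2, G1]. Beyond these cases, the best results I know are the following; see also the recent overview in [J].

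* **General ergodic media.** The theorem of [ATY] was extended by Qian, Tran and Yu [QTY] to radial profiles whose local minima decrease and whose local maxima increase with the radius. Gao [G2] treated min–max combinations of quasiconvex and quasiconcave Hamiltonians under a similar ordering condition. These proofs all reduce to pieces with convex level sets.
* **Finite range of dependence.** Under this additional assumption, Armstrong and Cardaliaguet [AC] treated positively homogeneous Hamiltonians. Feldman and Souganidis [FS] treated strictly star-shaped sublevel sets. See also [DSZ].
* **Counterexamples.** Ziliotto [Z] gave the first one. By [FS], $h-V$ fails to homogenize for some $V$ whenever $h$ has a strict saddle point. Radial functions have no strict saddle, and [QTY] conjectured that every coercive radial Hamiltonian homogenizes. A more general conjecture appears in [G2].

### New results

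**Theorem 1.** *Let $d=2$. If $t\mapsto H(tp,\omega)$ is nondecreasing on $[0,\infty)$ for all $p$ and $\omega$, then $H$ homogenizes.*

For qualitative homogenization of first-order equations in the plane, this removes the finite-range assumption from [AC] and [FS].

Call a continuous coercive $h:\mathbb R^d\to\mathbb R$ a **hat with $k$ rims** if there are compact convex sets $\{0\}=C_0\subset C_1\subset\dots\subset C_k$, each in the interior of the next, with the following properties. Put $C_{k+1}=\mathbb R^d$ and $h_j=(-1)^{k-j}h$. For $0\le j\le k$:

* $h_j=\min_{C_j}h_j$ on $\partial C_j$;
* along every ray starting in $C_j$, the function $h_j$ is nondecreasing on the part of the ray in $C_{j+1}\setminus C_j$.

The level sets between the rims need not be convex.

**Theorem 2.** *Let $d=2$. Then $h(p)-V(x)$ homogenizes for every hat $h$ and every potential $V$.*

For example, take
$$h(p)=(|p|^2-1)^2A(p),$$
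where $A>0$ is $C^1$, with $p\cdot DA\le0$ for $|p|\le1$ and $|DA|\le 3A/|p|$ for $|p|\ge1$. This is a hat: outside the unit disc, the derivative of $\log h$ along a ray from the disc is at least $4(|p|^2-1)^{-1/2}-3/|p|>0$. The case $A=1$ is the Hamiltonian of [ATY]. In general both the inner and the outer level curves are nonconvex.

**Theorem 3.** *Let $d\ge2$ and let $\varphi\in C([0,\infty))$ be coercive. Suppose that some $r_*>0$ is either a strict local minimum with $\varphi(r_*)>\min_{[0,r_*]}\varphi$, or a strict local maximum with $\varphi(r_*)<\max_{[0,r_*]}\varphi$. Then there are Lipschitz potentials $V$, with arbitrarily small supremum norm, for which $\varphi(|p|)-V(x)$ does not homogenize. Even convergence in law fails.*

**Corollary 4 (sharp form of the theorem of [ATY]).** *Let $d\ge2$, and let $\varphi$ be continuous and coercive with finitely many strictly monotone pieces. Then $\varphi(|p|)-V(x)$ homogenizes for every potential if and only if every local minimum point $r>0$ minimizes $\varphi$ over $[0,r]$ and every local maximum point $r>0$ maximizes $\varphi$ over $[0,r]$.*

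Sufficiency is due to [QTY, G2] and is recovered in Section 4. Necessity is new. For instance, the theorem of [ATY] is false for $(|p|^2-1)^2(|p|^2-4)^2$. This disproves the conjectures above. It also rules out the extension to arbitrary $\Phi(K(p))-V(x)$ announced in the 2013 preprint of [ATY].

Theorems 1 and 2 are false for $d\ge3$. Take a positive, 1-homogeneous $h$ whose level surface is smooth and has a point with principal curvatures of both signs. The restriction of $h$ to a suitable tangent 2-plane has a strict saddle. The counterexample of [FS], with $V$ depending on two variables, then applies.

### Ideas used from elsewhere

For Theorem 1 we construct correctors on an enlarged probability space, as in [CS]. We then show that the effective level curve is straight across each gap in the set of their slopes. Interpolation across such gaps is familiar from one-dimensional attractive particle systems [BGRS]. Here it is proved by a path-crossing argument and an area estimate.

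Section 4 uses the decomposition and the patching parameter of [ATY, QTY], together with an obstacle construction that replaces convexity.

For Theorem 3, a periodic potential first creates a saddle-like effective Hamiltonian, to which we apply barriers like those of [Z, FS]. Jin [J] uses this two-scale strategy for viscous equations, where diffusion creates the saddle. Our periodic construction is different.

## 2. Preliminaries

All differential inequalities are in the viscosity sense. A sub- or supersolution *at level $\mu$* refers to the equation $H(Du,x)=\mu$.

Let $v^\delta$ be the bounded solution of $\delta v^\delta+H(p+Dv^\delta,x)=0$. Both $\delta v^\delta$ and $Dv^\delta$ are bounded uniformly in $\delta$. Hence
$$H^*(p)=\limsup_{\delta\to0}\,-\delta v^\delta(0),\qquad H_*(p)=\liminf_{\delta\to0}\,-\delta v^\delta(0)$$
are translation invariant, and so almost surely constant. Call $H$ *regular* if $H^*=H_*=:\overline H$. We use four standard facts.

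**(F1)** If $H$ is regular, then almost surely $\delta v^\delta\to-\overline H(p)$ uniformly on $B_{R/\delta}$ for every $R$, and $H$ homogenizes. No convexity is needed; see [AS, Lemma 5.1] and [ATY, Section 3].

**(F2)** By comparison, $H^*$ and $H_*$ are continuous under locally uniform convergence of equi-coercive Hamiltonians.

**(F3)** If $U$ is a subsolution and $W$ is a supersolution at a strictly higher level, both locally Lipschitz, then $U-W$ has no local maximum.

**(F4)** Consider Lipschitz solutions of two evolution equations whose Hamiltonians and initial data agree for $|x|\le R$. They differ at $(0,T)$ by at most $T\,m(CT/R)$. Here $C$ depends on the Lipschitz bounds, and $m$ is a local modulus of continuity in $p$. To see this, compare each solution with the other plus $\kappa|x|+m(\kappa)t$, where $\kappa=CT/R$.

A *family of slope $p$* consists of equi-Lipschitz functions $u_R$ on $\overline B_R$, defined for large $R$, such that $\sup_{B_R}|u_R-p\cdot x|=o(R)$.

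**Lemma 5.** *If almost surely there is a family of slope $p$ of subsolutions at level $\mu$, then $H^*(p)\le\mu$. For supersolutions, $H_*(p)\ge\mu$. Conversely, if $H$ is regular and $\theta>0$, then almost surely some family of slope $p$ satisfies*
$$\overline H(p)-\theta\le H(Du_R,x)\le\overline H(p)+\theta.$$

*Proof.* Suppose $-\delta v^\delta(0)\ge\mu+4\theta$ along a sequence $\delta\to0$. Fix a small $\kappa>0$, then a large $s$, and put $R=s/\delta$. The function
$$u_R-\big(p\cdot x+v^\delta+\kappa\sqrt{1+|x|^2}\big)$$
attains its maximum over $\overline B_R$ at an interior point $z$, and $v^\delta(z)\le v^\delta(0)+o(1/\delta)$. Near $z$, the function in parentheses is therefore a supersolution at level $\mu+\theta$. This contradicts (F3).

The supersolution case is symmetric. For the converse, take $u_R=p\cdot x+v^{1/R}-v^{1/R}(0)$ and use (F1). ∎

## 3. Proof of Theorem 1

We prove that $H$ is regular. By (F2) we may add $c_0|p|$ to $H$, with $c_0>0$, and so assume
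$$H(tp,\omega)\ge H(p,\omega)+c_0(t-1)|p|\qquad(t\ge1).\tag{1}$$
Put $\mu_0=\max_\Omega H(0,\cdot)$. Since $-\delta v^\delta(x)\ge H(0,x)$ and almost every orbit is dense, $H_*\ge\mu_0$.

Fix $\mu>\mu_0$. In this section, "solution" means solution at level $\mu$. Choose $0<\lambda<\Lambda$ such that $H<\mu$ for $|p|\le\lambda$ and $H>\mu$ for $|p|\ge\Lambda$. Solutions on convex sets are $\Lambda$-Lipschitz. A solution in $B_r(z)$ satisfies
$$\min_{\overline B_r(z)}u\le u(z)-\lambda r,\tag{2}$$
because $u+\lambda\sqrt{s+|x-z|^2}$ has no interior minimum for $s>0$.

Let $\Sigma$ be the set of $p$ for which there is almost surely a family of solutions of slope $p$. It is a closed subset of $\{\lambda\le|p|\le\Lambda\}$. It meets each ray from the origin at most once. Indeed, if $p\in\Sigma$ and $t>1$, then (1) and Lemma 5, applied to $tu_R$, give $H_*(tp)>\mu$.

**Proposition 6.** *$\Sigma$ meets every ray from the origin.*

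This implies the theorem. Given $p\ne0$, choose $t>0$ with $tp\in\Sigma$. The corresponding functions $u_R/t$ have slope $p$. They are subsolutions if $t\ge1$ and supersolutions if $t\le1$. For $p=0$, the zero function is a subsolution. Thus for every $\mu>\mu_0$, either $H^*(p)\le\mu$ or $H_*(p)\ge\mu$. Since $H_*\ge\mu_0$, it follows that $H^*=H_*$.

The rest of the section proves Proposition 6.

### 3.1. Ergodic slopes

Let $Y$ be the compact space of pairs $(\omega,w)$, where $w:\mathbb R^2\to\mathbb R$ is $\Lambda$-Lipschitz and $w(0)=0$. It carries the continuous action
$$T_x(\omega,w)=(\tau_x\omega,\ w(\cdot+x)-w(x)).$$
Let $\mathcal M$ be the set of invariant probabilities on $Y$ that have first marginal $\mathbb P$ and are carried by the closed set where $w$ is an entire solution.

For ergodic $m\in\mathcal M$, the ergodic theorem for $Dw$ and the Arzelà–Ascoli theorem give a vector $q$ such that
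$$w(x)=q\cdot x+o(|x|)\quad m\text{-a.s.},\qquad \int w(e)\,dm=q\cdot e\quad(e\in\mathbb R^2).$$
Let $E$ be the set of these vectors. A set of full $m$-measure contains a $\sigma$-compact set of full measure, whose projection has full $\mathbb P$-measure. Hence $\overline E\subset\Sigma$. Since $\mathbb P$ is ergodic, almost every ergodic component of any $m\in\mathcal M$ also belongs to $\mathcal M$.

From now on, $\omega$ is such that the averages of $g(\tau_x\omega)$ over $RB$ converge to $\mathbb Eg$ as $R\to\infty$, for all $g\in C(\Omega)$ and all discs $B$. This holds almost surely.

Say that $u$ is *$(\eta,M)$-flat at $x$* if some $r\in E$ satisfies
$$\max_{|v|\le M}|u(x+v)-u(x)-r\cdot v|<\eta M.\tag{3}$$

**Lemma 7.** *Let $u$ be $\Lambda$-Lipschitz on $\mathbb R^2$ and a solution in each $R_nB$, where $R_n\to\infty$. Along a subsequence, the following holds. For every $\eta>0$, all large $M$, and then all large $n$, the function $u$ is $(\eta,M)$-flat at all but a proportion $\eta$ of the points of $R_nB$.*

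*Proof.* Take the law of $(\tau_x\omega,u(\cdot+x)-u(x))$ with $x$ uniform in $R_nB$, and pass to a weak limit $m$. This limit is invariant and has marginal $\mathbb P$. By stability it is carried by entire solutions. So $m\in\mathcal M$.

By ergodic decomposition, $m$-almost every $w$ is asymptotically linear with slope in $E$. Thus the set of pairs for which $w$ is $(\eta,M)$-flat at $0$ has measure tending to $1$ as $M\to\infty$. This set is open, so the portmanteau theorem gives the claim. ∎

For a unit vector $e$, Perron's method gives a solution in $\{x\cdot e>0\}$ with
$$\lambda\,x\cdot e\le u\le\Lambda\,x\cdot e.\tag{4}$$
Extend it by zero. Any locally uniform limit $\bar u$ of $u(R_n\cdot)/R_n$ also satisfies (4). So $\partial_e\bar u$ has positive average over some disc $B$ in the half-plane. For a limit measure $m$ as in Lemma 7, this average equals $\int w(e)\,dm$. Hence $q\cdot e>0$ for some $q\in E$.

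Now consider a ray that misses $\overline E$. It lies in a maximal open sector disjoint from $\overline E$. By the previous paragraph, the angle of this sector is less than $\pi$. Each of its sides contains exactly one point of $\overline E$; call these points $a^\pm$.

Our hypotheses are preserved by linear changes of variables, with new constants. We may therefore assume that the ray passes through $e_2$ and that
$$a^\pm=(\pm\alpha^\pm,1),\qquad\alpha^\pm>0.$$
We will show that $e_2\in\Sigma$.

Let $u$ be a solution in $\Pi=\{x_2>0\}$ satisfying (4) with $e=e_2$. Below, $C$ depends only on $\lambda,\Lambda,\alpha^\pm$. The parameter $\eta\in\{1/j:j\in\mathbb N\}$ is small in terms of the same quantities.

Choose $q^\pm\in E$ with $|q^\pm-a^\pm|<\eta$, and entire solutions $w^\pm=q^\pm\cdot x+o(|x|)$. For an integer $L\ge1$, call $x$ *$L$-typical* if, for both signs,
$$|w^\pm(y)-w^\pm(x)-a^\pm\cdot(y-x)|\le\eta|y-x|+L\qquad\text{for all }y.\tag{5}$$

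Under the ergodic measure defining $q^\pm$, the probability of the corresponding inequality at $x=0$ increases to $1$ with $L$. Apply the ergodic theorem in the plane and along the horizontal axis. Along the axis, the limiting densities are conditional probabilities, which also increase to $1$ almost surely. Projecting to $\Omega$, we can therefore choose $w^\pm$, for almost every $\omega$ and every $\eta$, so that:

**(T)** *The upper density of points that are not $L$-typical tends to $0$ as $L\to\infty$, both in $\mathbb R^2$ and in the line $\partial\Pi$.*

Put $f^\pm=w^\pm-u$.

### 3.2. Crossing paths

**Lemma 8.** *Let $U,W$ be Lipschitz on a closed rectangle $Q$ and solutions in its interior. For $z\in Q$ and $\epsilon>0$, there is a path in $Q$ from $z$ to $\partial Q$ on which*
$$U-W>(U-W)(z)-\epsilon\qquad\text{and}\qquad W<W(z)+\epsilon.$$

*Proof.* Call the two right-hand sides $c$ and $t$. Let $D$ be the component of $z$ in the relatively open set $\{U-W>c,\ W<t\}$. It is path connected. Suppose it misses $\partial Q$.

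Put $g(s)=s+\kappa/(t-s)$, with $\kappa>0$ so small that $U(z)-g(W(z))>c$. At $\partial D$, the upper limit of $U-g(W)$ is at most $c$. Hence $U-g(W)$ attains a maximum inside $D$. Since $g'>1$, (1) shows that $g(W)$ is locally a supersolution at a level above $\mu$. This contradicts (F3). ∎

**Lemma 9.** *Let $x,y\in\Pi$ satisfy $y_1<x_1$ and*
$$u(y)<\min_{s\ge0}u(x+se_2),\qquad w^+(x)<\min_{s\ge0}w^+(y+se_2).$$
*Then there are $b',b''\in\partial\Pi$ with*
$$b'_1<b''_1,\qquad w^+(b')>f^+(y)-1,\qquad w^+(b'')<f^+(x)+1.$$

*Proof.* Drop the superscript $+$. The hypotheses imply $f(y)>f(x)$. Take $\epsilon<1$ small and $Q=[-N,N]\times[0,N^2]$ with $N$ large. Lemma 8 gives two paths, which we stop on first reaching $\partial Q$:

* $\gamma'$ from $y$ to a point $b'$, on which $f>f(y)-\epsilon$ and $u<u(y)+\epsilon$;
* $\gamma''$ from $x$ to a point $b''$, on which $f<f(x)+\epsilon$ and $w<w(x)+\epsilon$.

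The bounds on $f$ make these paths disjoint. The bound on $u$ keeps $\gamma'$ off the upward ray from $x$. The bound on $w$ keeps $\gamma''$ off the upward ray from $y$.

Adding the vertical segments above $y$ and $x$, we obtain disjoint paths from $(y_1,N^2)$ to $b'$ and from $(x_1,N^2)$ to $b''$. Their endpoints cannot interlace on $\partial Q$. So $b'$ precedes $b''$ as we go down the left side, along the bottom, and up the right side.

Both coordinates of $q^+$ are positive. For large $N$, the function $w$ is therefore large on the top and right sides, so $b''$ is on the left side or the bottom. By (4), the height of $b'$ is bounded independently of $N$. At such heights $f$ is very negative on the left side, so $b'$ is on the bottom or the right side.

Given their order, both points lie on the bottom, where $f=w$. ∎

Call a real number *$\pm$-good* if it equals $w^\pm(b)$ for some $L$-typical $b\in\partial\Pi$. Let
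$$K=\{v:a^+\cdot v\ge0,\ a^-\cdot v\ge0\}.$$
This cone lies in $\overline\Pi$ and contains $e_2$ in its interior.

**Lemma 10.** *Suppose $x\in\Pi$ is $L$-typical and $f^\pm(x)$ is $\pm$-good for both signs. Then*
$$u(y)\ge u(x)-C(\eta|y-x|+L)\qquad(y\in x+K).$$

*Proof.* Let $t=\min_{s\ge0}u(x+se_2)$. We first prove
$$u(y)\ge t-C\mathcal E\quad(y\in x+K),\qquad\text{where }\mathcal E=\eta|y-x|+L.\tag{6}$$
This is trivial if $y_1=x_1$. By symmetry assume $y_1<x_1$, and drop the superscript $+$.

Put $y'=y+4\mathcal Ee_2$. By (5),
$$w(y+se_2)-w(x)\ge s/2-\mathcal E>0\qquad(s\ge4\mathcal E).$$
If $u(y')<t$, then Lemma 9 applies to $x$ and $y'$. Choose a typical $b\in\partial\Pi$ with $w(b)=f(x)$, and use (5) at $b$, with $\eta\le\alpha/2$. The inequality $w(b'')<w(b)+1$ gives $b''_1-b_1\le4L/\alpha$. Since $b'_1<b''_1$, it follows that $w(b')\le w(b)+7L$. Therefore
$$t-u(y')\le u(x)-u(y')<f(y')-f(x)\le8L.$$
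In all cases $u(y')\ge t-8L$, and the Lipschitz bound gives (6).

Now let $t$ be attained at $z=x+\rho e_2$. The disc $\overline B_{\kappa\rho}(z)$ lies in $x+K$, for some $\kappa\in(0,1)$ depending only on $\alpha^\pm$. By (2) and (6),
$$\lambda\kappa\rho\le C(2\eta\rho+L).$$
For small $\eta$ this gives $\rho\le CL$. Thus $t\ge u(x)-CL$, and (6) completes the proof. ∎

Suppose in addition that (3) holds at $x$, with $M\ge L/\eta$. Lemma 10 then gives $r\cdot v\ge-C\eta$ for all unit vectors $v\in K$. The dual cone of $K$ is generated by $a^+$ and $a^-$, and it meets $\overline E$ only in these two points. By compactness, $r$ is close to $a^+$ or to $a^-$ when $\eta$ is small.

Combining (3) and (5), we obtain a function $\theta(\eta)$, tending to $0$ with $\eta$, such that
$$\text{one of }f^+,f^-\text{ has oscillation at most }\theta(\eta)M\text{ on }B_M(x).\tag{7}$$

### 3.3. The area estimate

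Let $\bar u$ be any locally uniform limit of $u(R_n\cdot)/R_n$ with $R_n\to\infty$. Let $B\subset\Pi$ be a closed disc, and put $F=(f^+,f^-)$. Pass to the subsequence given by Lemma 7. We claim that
$$|F(R_nB)|\le C(\eta+\theta(\eta))\,|R_nB|\qquad\text{for large }n.\tag{8}$$
Choose first $L$ large, then $M\ge L/\eta$ large, and finally $n$ large. Split $R_nB$ into three parts.

1. *Points where $f^+$ or $f^-$ is not good.* On $R_nB$ we have $F=O(R_n)$. Since $q_1^\pm\ne0$, the function $w^\pm$ takes every value of this size on a segment of $\partial\Pi$ centered at $0$ and of length $O(R_n)$. Values that are not good are taken only at atypical points. By (T) and the Lipschitz bound, their measure is an arbitrarily small multiple of $R_n$ when $L$ is large. So the image of this part has area at most $\eta|R_nB|$.

2. *Points that are not typical, or where $u$ is not flat.* By (T) and Lemma 7, these have area at most $2\eta|R_nB|$. Their image has area at most $C\eta|R_nB|$.

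3. *The remaining points.* A maximal $M$-separated subset gives a cover by at most $C|R_nB|/M^2$ discs on which (7) holds. The image of each disc has area at most $C\theta(\eta)M^2$.

This proves (8).

Suppose that $\bar u$ is differentiable at $x_0\in\Pi$ and $\partial_2\bar u(x_0)\ne1$. The matrix $A$ with rows $a^\pm-D\bar u(x_0)$ has determinant
$$(\alpha^++\alpha^-)(1-\partial_2\bar u(x_0))\ne0.$$
Choose $\kappa>0$ with $|Av|\ge2\kappa|v|$ for all $v$. Choose $B=\overline B_\rho(x_0)\subset\Pi$ on which $\bar u$ is within $\kappa\rho/4$ of its linearization.

For $\eta<\kappa/4$ and large $n$, the map $F(R_n\cdot)/R_n$ is within $\kappa\rho$, on $B$, of an affine map with linear part $A$. By Brouwer's fixed point theorem, its image contains a disc of radius $\kappa\rho$. Then (8) gives $\kappa^2\le C(\eta+\theta(\eta))$, which is false for small $\eta$.

Thus $\partial_2\bar u=1$ almost everywhere in $\Pi$, and so $\bar u=x_2$. We have shown that, almost surely, $u(Rx)/R\to x_2$ locally uniformly in $\overline\Pi$.

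It remains to recenter. For $R\in\mathbb N$, let $D_R(\omega)$ be the infimum of $R^{-1}\sup_{B_R}|v-x_2|$ over all solutions $v$ in $B_R$. By compactness, $D_R$ is lower semicontinuous, hence measurable. We have proved that $D_R(\tau_{Re_2}\omega)\to0$ almost surely. By Egorov's theorem, this convergence is uniform on a set $\Omega'$ of positive probability.

By the ergodic theorem, almost surely, for every large $R$ there is $y\in B_{R/2}(-Re_2)$ with $\tau_y\omega\in\Omega'$. Since $B_R(y+Re_2)\supset B_{R/2}$, we obtain a family of solutions of slope $e_2$. This proves Proposition 6 and Theorem 1. ∎

## 4. Proof of Theorem 2

We show by induction on the number $k$ of rims that $h-V$ is regular for every potential. Section 3 covers $k=0$. The induction step works in every dimension.

Let $k\ge1$ and write $\mathcal C=C_k$. Normalize so that $\inf V=0$ and $h=0$ on $\partial\mathcal C$. Then $h\ge0$ everywhere. Put
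$$h^+=h\,\mathbf 1_{\mathbb R^d\setminus\mathcal C},\qquad h^-=h\,\mathbf 1_{\mathcal C}-\operatorname{dist}(\cdot,\mathcal C).$$
The sublevel sets of $h^+$ are star-shaped about every point of $\mathcal C$. The function $\check h(p)=-h^-(-p)$ is a hat with $k-1$ rims.

Fix $p$. Let $A$ be the effective Hamiltonian of $h^+-V$ at $p$. Then $A\ge0$, because $h^+\ge0$ and $\inf V=0$. For $\sigma\in[0,1]$, let $-\beta_\sigma$ be the effective Hamiltonian of $\check h+\sigma V$ at $-p$. Then $\beta_\sigma$ is continuous in $\sigma$, and $\beta_0=h^-(p)$.

Changing the sign of the functions in Lemma 5 gives, for each $\theta>0$, a family of slope $p$ with
$$\beta_\sigma-\theta\le h^-(Du_R)-\sigma V\le\beta_\sigma+\theta.\tag{9}$$

Put $H=h-V$ and $\mu=\max(A,\beta_1)\ge0$. Since $h\ge h^\pm$, Lemma 5 gives $H_*(p)\ge\mu$. It remains to find a family of slope $p$ of subsolutions at level $\mu+3\theta$.

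**Case $p\in\mathcal C$.** If $h(p)\le\mu+2\theta$, use $p\cdot x$. Otherwise choose $\sigma$ with $\beta_\sigma=\mu+2\theta$. By (9), $h^-(Du_R)>0$, and hence $Du_R\in\mathcal C$, almost everywhere. Since $\mathcal C$ is closed and convex, all superdifferentials of $u_R$ lie in $\mathcal C$, where $h=h^-$. As $\sigma V\le V$, (9) gives the required inequality.

**Case $p\notin\mathcal C$.** Take $u=u_R$ of slope $p$ with
$$h^+(Du)-V\le\mu+\theta\quad\text{in }B_R.\tag{10}$$
Extend $u$ to $\mathbb R^d$ so that $|u-p\cdot x|\le\rho=o(R)$, with a Lipschitz constant $\Lambda$ independent of $R$.

Let $N$ be the Minkowski gauge of $\mathcal C$. Let $\tilde u$ be the supremum of all continuous subsolutions $w\le u$ of $1-N(Dw)=0$. This class contains $p\cdot x-\rho$ and is preserved by $w\mapsto w(\cdot+z)-\Lambda|z|$. Hence $\tilde u$ is $\Lambda$-Lipschitz and has slope $p$.

The function $\tilde u$ is itself a subsolution of $1-N(Dw)=0$, so its superdifferentials avoid the interior of $\mathcal C$. By Perron's argument it is a supersolution in the open set $\{\tilde u<u\}$. Thus $D\tilde u\in\mathcal C$ almost everywhere in that set.

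We claim that $\tilde u$ satisfies (10). Suppose $f$ is smooth with $Df\in\mathcal C$, and $\zeta$ is smooth with $0<\zeta'\le1$. Every superdifferential of $f+\zeta(u-f)$ has the form $Df+\zeta'(q-Df)$ with $q\in D^+u$. By star-shapedness, this function satisfies (10). Letting $\zeta(s)\to\min(s,0)$ shows that $\min(u,f)$ does too.

By mollifying $\tilde u$, we deduce that $\min(u-s,\tilde u)$ satisfies (10) in $B_R\cap\{\tilde u<u\}$, for each $s>0$. Near every other point of $B_R$, this minimum equals $u-s$. Letting $s\to0$ proves the claim.

Since $h=h^+$ outside the interior of $\mathcal C$, the functions $\tilde u$ are the required subsolutions. ∎

Under the condition of Corollary 4, $\varphi(|p|)$ is a hat whose rims are spheres. Every hat without rims that occurs in the induction is then level-set convex. Coercive level-set convex Hamiltonians are regular in all dimensions ([AS]; [G3, Section 2]). This proves sufficiency in Corollary 4. Necessity follows from Theorem 3.

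## 5. Proof of Theorem 3

It suffices to treat $d=2$, since $V$ may be taken independent of the other variables.

Put $\psi(r)=\pm(\varphi(r_*r)-\varphi(r_*))$, with the plus sign in the case of a minimum. If $u$ solves $u_t+\psi(|Du|)=V$, then $\pm u(r_*x,t)-\varphi(r_*)t$ solves the equation for $\varphi$ with potential $\pm V(r_*x)$. So we may work with $\psi$.

There are $0<r_0<r_1<1<r_2$ with
$$\psi(r_0)<0,\qquad\psi(1)=0,\qquad\psi>0\ \text{ on }[r_1,r_2]\setminus\{1\}.$$
Redefine $\psi(r)=\psi(r_2)+r-r_2$ for $r>r_2$. We check at the end that this does not affect the solution we construct. Fix any
$$0<\nu<\tfrac14\min\{-\psi(r_0),\psi(r_1),\psi(r_2)\}.$$

Choose $\alpha\in(0,\pi/4)$ so small that $\sin\alpha<r_0$, $\cos2\alpha>r_1$, and $\psi\le\nu$ on $[\cos2\alpha,1]$. Then choose $\cos(\alpha/2)<a<b<\rho<1$ with
$$m:=\max_{[b,1]}\psi<\min_{[r_1,a]}\psi.$$
Set
$$q_\pm=\rho(\cos\alpha,\pm\sin\alpha),\qquad p_*=(\rho\cos\alpha)\,e_1.$$
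The segments $[q_-,q_+]$ and $[r_1e_1,r_2e_1]$ cross at $p_*$. Moreover $0<m\le\nu$, and $0\le\psi(|q|)\le\nu$ on $[q_-,q_+]$.

### 5.1. A periodic potential that breaks the ring of minima

Recall from [LPV] that a continuous, coercive, periodic Hamiltonian admits, for each $p$, a solution $w$ at a unique level $\overline H(p)$ such that $w-p\cdot x$ is periodic. Sub- and supersolutions of this form bound $\overline H(p)$ from above and below, respectively.

**Proposition 11.** *There is a Lipschitz $\mathbb Z^2$-periodic $V_0$ with $|V_0|\le\nu$ such that the effective Hamiltonian $\overline H_0$ of $\psi(|p|)-V_0$ satisfies*
$$\overline H_0(q_\pm)\le0,\qquad\overline H_0(\sigma e_1)>0\quad(r_1\le\sigma\le r_2).$$

We use the following elementary lemma twice.

**Lemma 12.** *Let $O\subset\mathbb R^2$ be open and connected, let $q,q'\in O$, and let $r>0$. There is a smooth $f$ with $Df\in O$, equal to $q\cdot x$ outside $B_r$ and to $q'\cdot x$ near $0$.*

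*Proof.* For $q,q'$ in a small neighborhood of any given point of $O$, take $q\cdot x+\zeta(x)(q'-q)\cdot x$ with a cutoff $\zeta$. The rescaling $f\mapsto sf(\cdot/s)$ shows that the property is independent of $r$ and transitive in $(q,q')$. Connectedness finishes the proof. ∎

*Proof of Proposition 11.* Let
$$O=\{q:b<|q|<1,\ \alpha/2<\arg q<\pi-\alpha/2\}.$$

**Step 1: ridges.** Suppose $f$ is smooth, $Df\in O$, and $f-q_+\cdot x$ is periodic. Write $e(z)=Df(z)/|Df(z)|$. There are $\kappa,l>0$ such that
$$f(z+se(z))\ge f(z)+(b+\kappa)s\qquad(z\in\mathbb R^2,\ 0\le s\le l).$$
For an integer $N>2/(\kappa l)$, define
$$g(x)=\max_{z\in N^{-1}\mathbb Z^2,\ 0\le s\le l}\big\{f(z)+bs-|x-z-se(z)|\big\}.$$
The maximum exists because $\sup|Df|<1$. The function $g$ is 1-Lipschitz, and $g-q_+\cdot x$ is periodic.

Each term is at most $f(x)-\kappa s$, while the nearest grid point gives $g\ge f-2/N$. Thus $|g-f|\le2/N$, and every maximizer has $s<l$.

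Let $q\in D^+g(x)$, and let $(z,s)$ be a maximizer at $x$. If $x\ne z+se(z)$, a smooth cone touches $g$ from below at $x$, so $|q|=1$. Otherwise $g(x+te(z))\ge g(x)+bt$ for small $t>0$, so $b\le|q|\le1$. The second case occurs only on the segments $[z,z+le(z)]$, which we call *ridges*.

**Step 2: two subsolutions.** The point $\ell=r_0e_2$ lies in the interior of the triangle with vertices
$$q_1=q_+,\qquad q_2=\rho e_2,\qquad q_3=\rho(-\cos\alpha,\sin\alpha),$$
all of which belong to $O$. Hence $\max_i(q_i-\ell)\cdot x\ge c|x|$ for some $c>0$.

By Lemma 12, there are functions $f_i$ as in Step 1 that equal $q_i\cdot x$ on a common disc $\overline B_r$, with $r<1/4$. Approximate them by functions $g_i$ as in Step 1, with error less than $cr/4$. Define
$$u_+=\max\{g_1,g_2,g_3,\ \ell\cdot x+cr/2\}\quad\text{in }B_r,$$
and $u_+=\max_ig_i$ in the rest of the unit cell centered at $0$. Extend so that $u_+-q_+\cdot x$ is periodic.

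The affine term is inactive near $\partial B_r$. It is the only active term on some disc $B_{2s_0}$. Put $u_-(x_1,x_2)=u_+(x_1,-x_2)$.

Let $\Gamma$ be the union of the ridges of the $g_i$ and their reflections in the horizontal axis. Modulo $\mathbb Z^2$, it is a finite union of segments whose unit directions $e$ satisfy
$$|e\cdot e_1|\le\cos(\alpha/2).\tag{11}$$
A superdifferential of a maximum is a superdifferential of each active term. Therefore every $q\in D^+u_\pm(x)$ satisfies one of the following:

* $|q|=r_0$;
* $|q|=1$ and $x\notin B_{2s_0}+\mathbb Z^2$;
* $b\le|q|\le1$ and $x\in\Gamma\setminus(B_{2s_0}+\mathbb Z^2)$.

Let $\zeta$ be a smooth periodic cutoff with values in $[0,1]$, equal to $1$ on $B_{s_0}$ and to $0$ off $B_{2s_0}+\mathbb Z^2$. For a small $\xi>0$, to be chosen below, set
$$V_0=(1-\zeta)\,m\,\big(1-\operatorname{dist}(\cdot,\Gamma)/\xi\big)_+-\nu\zeta.$$
In each of the three cases, $\psi(|q|)\le V_0(x)$. Hence $\overline H_0(q_\pm)\le0$.

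**Step 3: large horizontal slopes.** Let $\Gamma_\xi$ be the closed $\xi$-neighborhood of $\Gamma$, and put
$$\sigma_1=1-\tfrac12(1-r_1)|B_{s_0}|\in(r_1,1).$$
Suppose $\overline H_0(\sigma e_1)\le0$. The corresponding solution $w$ satisfies $\psi(|Dw|)\le V_0$ almost everywhere. Thus $|Dw|\le r_1$ on $B_{s_0}$, $|Dw|\le1$ off $\Gamma_\xi$, and $|Dw|\le r_2$ everywhere. Integrating $\partial_1w$ over a cell gives
$$\sigma\le1-(1-r_1)|B_{s_0}|+r_2\,|\Gamma_\xi\cap[0,1]^2|<\sigma_1$$
when $\xi$ is small. So $\overline H_0(\sigma e_1)>0$ for $\sigma\ge\sigma_1$.

**Step 4: the remaining horizontal slopes.** We first construct a smooth $v$, independent of $\xi$, such that $v-\sigma_1x_1$ is periodic and
$$|Dv|<1\ \text{ everywhere},\qquad|Dv|<a\ \text{ on }\Gamma.\tag{12}$$

Regard $\Gamma$ as a periodic plane graph with straight edges. Apply Lemma 12 at each vertex, using as open set the $\epsilon$-neighborhood of the segment $[0,\sigma_1e_1]$. This gives a periodic perturbation $v_0$ of $\sigma_1x_1$ that has its gradient in this neighborhood and is constant near each vertex.

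Choose $\vartheta\in C_c^\infty(\mathbb R)$ with $\vartheta(0)=0$, $\vartheta'(0)=1$ and $-\epsilon\le\vartheta'\le1$. Along each edge, in tangential and normal coordinates $(s,n)$, subtract from $v_0$ the function
$$\partial_nv_0(s,0)\,\delta\,\vartheta(n/\delta).$$
These corrections vanish near the vertices, so their supports are disjoint for small $\delta$.

Up to errors $O(\delta)$, each correction preserves the tangential derivative and multiplies the normal derivative by $1-\vartheta'\in[0,1+\epsilon]$. On the edge itself, the normal derivative becomes zero. By (11), the resulting function $v$ satisfies
$$|Dv|\le(1+\epsilon)(\sigma_1+\epsilon)+O(\delta)\ \text{ everywhere},\qquad|Dv|\le\cos(\alpha/2)+\epsilon\ \text{ on }\Gamma.$$
Taking $\epsilon$ and then $\delta$ small proves (12).

Now fix $\xi$ so small that Step 3 applies and $|Dv|\le a$ on $\Gamma_\xi$. For $t\in[0,1]$, put
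$$\beta_t=(1-t)r_1+t\max(r_1,|Dv|).$$
On $\Gamma_\xi$ we have $\beta_t\in[r_1,a]$ and $V_0\le m$. Elsewhere $\beta_t\in[r_1,1)$ and $V_0\le0$. Hence $\min(\psi(\beta_t)-V_0)>0$.

Let $\sigma\in[r_1,\sigma_1]$. The effective Hamiltonian of $|p|-\beta_t(x)$ at $\sigma e_1$ is continuous in $t$. It is nonnegative at $t=0$. It is nonpositive at $t=1$, because $(\sigma/\sigma_1)v$ is a subsolution. So for some $t$ there is a solution of $|Dw|=\beta_t$ with $w-\sigma x_1$ periodic.

Every $q\in D^-w(x)$ has $|q|=\beta_t(x)$. Indeed, the supersolution property gives one inequality, and the local Lipschitz bound gives the other. Thus $w$ is a supersolution for $\psi(|p|)-V_0$ at a positive level, and $\overline H_0(\sigma e_1)>0$. ∎

### 5.2. The random potential

For $c\in[0,1]$, let $G(p,c)$ be the effective Hamiltonian of
$$\psi(|p|)-(1-c)V_0(y)-c\nu.$$
It is continuous, coercive in $p$, and Lipschitz and nonincreasing in $c$. Also $G(p,1)=\psi(|p|)-\nu$. By Proposition 11, there is $\gamma>0$ such that, for all $c$ and for $i=1,2$,
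$$G(q_\pm,c)\le0,\qquad G(\cdot,1)\le0\ \text{ on }[q_-,q_+],\tag{13}$$
$$G(r_ie_1,c)\ge\gamma,\qquad G(\cdot,0)\ge\gamma\ \text{ on }[r_1e_1,r_2e_1].\tag{14}$$

**A stationary field of lines.** For $k\ge1$, take a family of parallel lines with spacing $L_k=2^{k^2}$, horizontal for even $k$ and vertical for odd $k$. Give the families independent uniform shifts, and let $d_k(x)$ be the distance to the $k$th family. Set $\chi_0=0$ and
$$\chi_k=\max(\chi_{k-1},1-d_k)\quad(k\text{ even}),\qquad\chi_k=\min(\chi_{k-1},d_k)\quad(k\text{ odd}).$$
These fields are stationary, 1-Lipschitz, and take values in $[0,1]$.

By the Borel–Cantelli lemma, almost surely $d_k(0)\ge L_k/k^2$ for all large $k$. Hence $\chi=\lim\chi_k$ exists. For large $k$, it equals $\chi_k$ on the disc about $0$ of radius $R_k=L_{k+1}/(k+1)^2-1$. Put $T_k=kL_k$, so that $L_k=o(T_k)$ and $T_k=o(R_k)$.

Let $\bar u$ solve
$$\bar u_t+G(D\bar u,\chi(x))=0,\qquad\bar u(x,0)=p_*\cdot x,$$
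and define $\bar u_k$ in the same way with $\chi_k$.

For even $k$, we have $\chi_k=1$ on a line $\{x_2=z\}$ with $|z|\le L_k$. By (13), the function
$$p_*\cdot x-\rho\sin\alpha\,|x_2-z|$$
is a subsolution lying below the initial data. So $\bar u_k(0,T_k)\ge-L_k$.

For odd $k$, we have $\chi_k=0$ on a line $\{x_1=z\}$ with $|z|\le L_k$. By (14), the function
$$|p_*|z+\max\{r_1(x_1-z),\,r_2(x_1-z)\}-\gamma t$$
is a supersolution lying above the initial data. So $\bar u_k(0,T_k)\le CL_k-\gamma T_k$.

By (F4), almost surely
$$\liminf_{k\text{ even}}\frac{\bar u(0,T_k)}{T_k}\ge0,\qquad\limsup_{k\text{ odd}}\frac{\bar u(0,T_k)}{T_k}\le-\gamma.\tag{15}$$

**Return to the radial equation.** Let $y$ be uniform on the torus and independent of $\chi$. For a small fixed $\eta>0$, set
$$V(x)=(1-\chi(x))\,V_0(x/\eta+y)+\nu\chi(x).$$
This field is stationary and uniformly Lipschitz, with $|V|\le\nu$. Let $u$ solve $u_t+\psi(|Du|)=V$ with initial data $p_*\cdot x$. We claim that, for a sufficiently small deterministic $\eta$,
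$$|u-\bar u|\le\gamma(1+t)/4\qquad\text{on }\mathbb R^2\times[0,\infty).\tag{16}$$

By coercivity, $\bar u(\cdot,t)$ has a Lipschitz constant $\Lambda$ independent of $t$ and $\chi$. Start the two equations from the same $\Lambda$-Lipschitz data. As $\eta\to0$, the difference of their solutions tends to zero on $\mathbb R^2\times[0,1]$. This convergence is uniform in the point, the data, the phase $y$, and the 1-Lipschitz function $\chi:\mathbb R^2\to[0,1]$.

To see the uniformity, take a sequence violating it. Translate the offending spatial points to the origin and subtract constants from the data. Along a subsequence, the data, phases and functions $\chi$ converge locally uniformly. Periodic homogenization by perturbed test functions [E] then shows that both sequences of solutions have the same locally uniform limit, a contradiction.

Fix $\eta$ so that this difference is at most $\gamma/4$. Apply the bound with data $\bar u(\cdot,j)$ for $j=0,1,2,\dots$. Since the solution operators are contractions in the supremum norm, the errors add, which gives (16).

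By (15) and (16), almost surely
$$\liminf_{k\text{ even}}\frac{u(0,T_k)}{T_k}\ge-\frac\gamma4,\qquad\limsup_{k\text{ odd}}\frac{u(0,T_k)}{T_k}\le-\frac{3\gamma}4.\tag{17}$$
This event has full probability under almost every ergodic component of the law of $V$. Replace the law by one such component. Then $V$ is a potential.

Comparison gives $|u_t|\le2\nu$, so $\psi(|Du|)\le3\nu<\psi(r_2)$ almost everywhere. Hence $|Du|\le r_2$, and $u$ also solves the equation with the unmodified $\psi$.

Finally, return to $\varphi$ and rescale. By (17), for each fixed $t>0$, the values $u^{\varepsilon_k}(0,t)$ with $\varepsilon_k=t/T_k$ are asymptotically on opposite sides of a deterministic interval of length $\gamma t/2$, according to the parity of $k$.

Replace the linear data by bounded Lipschitz data that agree with them on $B_1$. By (F4), this changes $u^\varepsilon(0,t)$ by $o(t)$ as $t\to0$, uniformly in $\varepsilon$ and $\omega$. For small $t$ the separation persists, so $u^\varepsilon(0,t)$ does not converge in law. ∎
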